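# A new lower bound for the strength of the graph minor theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedman, Robertson and Seymour showed in 1987 that the graph minor theorem implies the well-foundedness of $\psi_0(\Omega_\omega)$. We raise this bound to $\psi_0(\Omega_\omega^2)$. Consequently the graph minor theorem is strictly stronger than its restrictions to bounded tree-width and to surfaces. Even for $K_9$-minor-free graphs, it is unprovable in $\Pi^1_1$-comprehension with full induction.

## 1. Introduction

The graph minor theorem (GMT) states that in every infinite sequence of finite graphs, some graph is a minor of a later one [10]. Its logical strength is a long-standing question. We use Buchholz's ordinal notations [2], and write $\mathrm{WO}(a)$ for the statement that there is no infinite descending sequence of notations below $a$.

### Previous results

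Friedman, Robertson and Seymour [6] proved that GMT for bounded tree-width is equivalent to Friedman's extended Kruskal theorem [12]. Hence GMT implies $\mathrm{WO}(\psi_0(\Omega_\omega))$ and is unprovable in $\Pi^1_1\text{-}\mathsf{CA}_0$. By [6] and work of Krombholz [7] (see [8, §2]), each of the following is *equivalent* to $\mathrm{WO}(\psi_0(\Omega_\omega))$ over $\mathsf{ACA}_0$:

- the extended Kruskal theorem;
- GMT for bounded tree-width;
- GMT for planar graphs;
- the statement that GMT holds on every fixed surface.

Krombholz and Rathjen [8] gave the upper bound $\Pi^1_1\text{-}\mathsf{CA}_0+\Pi^1_2\text{-BI}+\Pi^1_3\text{-IND}$ for the full theorem. They place its ordinal between $\psi_0(\Omega_\omega)$ and $\psi_0(\Omega_\omega^{\omega^\omega})$, and they raise the problem of improving the lower bounds for the minor and immersion theorems [8, §4].

To my knowledge, the 1987 bound has not been improved. In particular, it was open whether GMT is stronger than the four statements above. It was also open whether GMT is provable in $\Pi^1_1\text{-}\mathsf{CA}$, the system with full induction, whose ordinal is $\psi_0(\Omega_\omega\cdot\varepsilon_0)$.

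### New results

**Theorem A.** For each $k\ge1$ there is a map $t\mapsto\Gamma_k(t)$ from the notations below $\psi_0(\Omega_\omega\cdot\Omega_k)$ to finite simple $K_{k+8}$-minor-free graphs such that
$$\Gamma_k(s)\text{ is a minor of }\Gamma_k(t)\ \Longrightarrow\ s\le t .$$
The map is primitive recursive in $k$ and $t$.

**Theorem B.**

1. $\mathsf{RCA}_0$ proves $\mathrm{GMT}\to\mathrm{WO}(\psi_0(\Omega_\omega^2))$.
2. The minor order on finite graphs has maximal order type at least $\psi_0(\Omega_\omega^2)$.
3. $\Pi^1_1\text{-}\mathsf{CA}$ does not prove GMT for $K_9$-minor-free graphs. The four statements listed above do not imply GMT, even over $\Pi^1_1\text{-}\mathsf{CA}$.

Section 7 shows that the labelled immersion theorem is also unprovable in $\Pi^1_1\text{-}\mathsf{CA}$.

### Method

The guiding idea is that of Buriola and Weiermann [4], who build on Arai [1]. A well-quasi-ordering theorem *with labels* yields a well-ordering principle $\mathrm{WO}(X)\to\mathrm{WO}(g(X))$. Feeding the output back in as labels, one reaches the least ordinal closed under $g$. They pass in this way from $\vartheta(\Omega^\omega\cdot X)$ to $\vartheta(\Omega^{\omega+1})$.

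Our $g$ is essentially $X\mapsto\psi_0(\Omega_\omega\cdot X)$. Krombholz and Rathjen [8, §4] related this function to labelled trees with a gap condition. As GMT has no labels, we must carry out the iteration inside the graphs. A label is a subgraph attached at the centre of a large cylindrical grid, and it encodes further terms of the same notation system. Planarity prevents a minor model from separating a label from its grid by a small cut.

Representing gap labels by sizes of separators goes back to [6], and our "bulks" are a simple form of tangles [9]. Minor models give us only a weak kind of tree map, which need not preserve the tree order. Section 3 shows that these maps still reflect the order of Buchholz's normal forms.

## 2. Ordinal notations

We recall the system of [2]. A *term* is a finite list $a_1+\dots+a_l$ of *principal terms*, called its summands. The empty list is $0$. A principal term has the form $D_mb$, with *index* $m\le\omega$ and a term $b$ as *argument*.

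Principal terms are compared first by index and then by argument. Lists are compared lexicographically, a proper initial segment being smaller. Put
$$G_m(a_1+\dots+a_l)=\bigcup_iG_m(a_i),\qquad G_m(D_jb)=\begin{cases}\{b\}\cup G_m(b)&\text{if }j\ge m,\\ \emptyset&\text{if }j<m.\end{cases}$$
A term belongs to $OT$ if all sums in it are weakly decreasing and every subterm $D_mb$ satisfies
$$c<b\quad\text{for all }c\in G_m(b).\tag{NF}$$
From now on all terms are in $OT$.

Reading $D_m$ as $\psi_m$, each term below $D_10$ denotes the order type of its predecessors. Moreover $\psi_k(0)=\Omega_k$ for $k\geq 1$, and $\psi_\omega(\alpha)=\omega^{\Omega_\omega+\alpha}$ for $\alpha\le\Omega_\omega$ [2]. Thus
$$\theta_k:=D_0D_\omega D_k0\quad(1\le k<\omega)\qquad\text{and}\qquad\theta:=D_0D_\omega D_\omega0$$
denote $\psi_0(\Omega_\omega\cdot\Omega_k)$ and $\psi_0(\Omega_\omega^2)$.

**Lemma 2.1.**
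(a) Every $t<\theta$ is below some $\theta_k$.
(b) If $t<D_0D_\omega c$, then all summands of $t$ have index $0$, and every subterm $D_\omega d$ of $t$ has $d<c$.

*Proof.* (a) We may assume that $t$ has a first summand $D_0b$. If $b$ begins with $D_\omega d$, then $d<D_\omega0$, so $d<D_k0$ for some $k$, and $t<\theta_k$. Otherwise $t<\theta_1$.

(b) Each summand of $t$ is $D_0b$ with $b<D_\omega c$. All arguments occurring inside $b$ lie in $G_0(b)$ and hence are below $b$. A subterm $D_\omega d$ of $b$ is a summand of $b$ or of one of these arguments. So $D_\omega d\le b<D_\omega c$. ∎

Let $a{\restriction}m$ be the sum of the summands of $a$ of index at least $m$. These form an initial segment of $a$, so $a\le b$ implies $a{\restriction}m\le b{\restriction}m$.

**Lemma 2.2.** Let $D_{m_0}b_0,\dots,D_{m_l}b_l$ be terms with $l\ge1$, each after the first being a summand of the preceding argument. If $m_i\ge m_0$ for all $i$, then $b_l{\restriction}m_l<b_0{\restriction}m_l$.

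*Proof.* Take the largest $i<l$ with $m_i\le m_l$. Then $m_{i+1},\dots,m_l$ are all at least $m_l\ge m_i$. So $b_l\in G_{m_i}(b_i)$, and (NF) gives $b_l<b_i$. Also $i=0$ or $b_i\in G_{m_0}(b_0)$, so $b_i\le b_0$. Hence
$$b_l{\restriction}m_l\le b_i{\restriction}m_l\le b_0{\restriction}m_l .$$
The middle term has the summand $D_{m_{i+1}}b_{i+1}$, which contains $b_l$ as a proper subterm. It is therefore a longer expression than the left term, and the first inequality is strict. ∎

For a finite family $C$ of principal terms, let $\Sigma C$ be their sum in weakly decreasing order. The order on such sums is the multiset order, so merging families is monotone in each of them.

**Lemma 2.3.** Let $g:C\to C'$ be a map between finite families of principal terms. Suppose each fibre $g^{-1}(d)$ either is a single term $\le d$ or consists of terms $<d$. Then $\Sigma C\le\Sigma C'$.

*Proof.* We have $\Sigma g^{-1}(d)\le d$ for each $d$. Merge these inequalities. ∎

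## 3. Weighted trees

In a rooted tree $T$, let $T_u$ be the subtree consisting of $u$ and its descendants. If $u$ is not the root, let $u^-$ be its parent and $e_u$ the edge $u^-u$.

Fix $r\ge1$. An **$r$-tree** is a finite rooted tree with three kinds of nodes: the root $\rho$, *main nodes* and *caps*. Each $u\ne\rho$ has an integer weight $w(u)\ge1$, also called the weight of $e_u$. We require:

- Each main node $u$ has exactly one cap child $u^*$, and all caps arise in this way.
- Caps have weight $r+1$, and main nodes do not.
- Children of the root and children of caps have weight at most $r$.

Let $f:S\to T$ be an injection between the node sets of two $r$-trees. For non-root nodes $u\in S$ and $v\in T$, write
$$u\trianglelefteq v\quad\text{if}\quad w(u)=w(v)\ \text{ and }\ f^{-1}(T_v)=S_u .$$
Call $f$ **tight** if it preserves the three kinds of nodes, satisfies $f(u^*)=f(u)^*$ for main $u$, and has this property:

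$(*)$ If $e_v$ lies on the path between $f(u^-)$ and $f(u)$, then $w(u)<w(v)$ or $u\trianglelefteq v$.

For a tight map, $(*)$ gives $u^*\trianglelefteq f(u)^*$.

Now fix $k\ge1$ and put $r=k+1$. For $t<\theta_k$ we define an $r$-tree $T(t)$. It has a main node $u$ for each occurrence of a principal subterm of $t$. We write $[u]$ for that subterm.

The summands of $t$ are the children of $\rho$. If $[u]=D_mb$, the summands of $b$ of finite index are children of $u$, and those of index $\omega$ are children of $u^*$. Caps have weight $k+2$. A main node of index $m$ has weight
$$m+1\ \text{ if }m<k,\qquad k+1\ \text{ if }m=\omega,\qquad m+3\ \text{ if }k\le m<\omega .$$
The weight determines the index, and it increases strictly with the index on finite indices.

**Proposition 3.1.** If $s,t<\theta_k$ and there is a tight map $f:T(s)\to T(t)$, then $s\le t$.

*Proof.* Write $S=T(s)$ and $T=T(t)$. We prove, by induction on $|S_u|$, that for main nodes
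$$u\trianglelefteq v\ \Longrightarrow\ [u]\le[v].\tag{1}$$

*Comparison of children.* Let $C$ be a set of main children of a node $p$. Suppose that (1) holds for them and that $f(C)\subseteq T_{f(p)}$. For $c\in C$, let $g(c)$ be the child of $f(p)$ whose subtree contains $f(c)$. This child is main: only main nodes have cap children, and if $p$ is main then $p^*\trianglelefteq f(p)^*$. By $(*)$ there are two possibilities.

- We have $c\trianglelefteq g(c)$. Then $[c]\le[g(c)]$, and $c$ is alone in its fibre.
- We have $w(c)<w(g(c))$. Then $p$ is main, since children of roots all have weight $1$ and children of caps all have weight $k+1$. So both indices are finite, and $c$ has the smaller one.

Thus $g$ does not lower indices, and Lemma 2.3 applies to it.

*Induction step.* Let $u\trianglelefteq v$ and $v'=f(u)\in T_v$. Write
$$[u]=D_ma,\qquad[v]=D_mb,\qquad[v']=D_{m'}b' .$$
Since $u^*\trianglelefteq v'^*$, comparing the children of $u^*$ gives
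$$a{\restriction}\omega\le b'{\restriction}\omega.\tag{2}$$

If $v'=v$, all main children of $u$ are mapped into $T_{v'}$. Comparing them and merging with (2) gives $a\le b$.

Suppose $v'\ne v$. Since $f(u^-)\notin T_v$, property $(*)$ shows that every node on the path from $v$ to $v'$ has weight at least $w(u)$. This excludes $m=\omega$. Indeed, in that case Lemma 2.1(b) shows that $v^*$ is a leaf and that the main children of $v$ have weight at most $k$. So $m$ is finite, and all main nodes on the path have index at least $m$. Lemma 2.2 gives
$$b'{\restriction}m'<b{\restriction}m'.\tag{3}$$

We claim that $a{\restriction}m'\le b'{\restriction}m'$. For $m'=\omega$ this is (2). For finite $m'$, let $c$ be a main child of $u$ of index at least $m'$, so that $w(c)\ge w(v')$. If $f(c)\notin T_{v'}$, then $(*)$ gives $c\trianglelefteq v'$. This is impossible, as it would put $f(c)$ in $T_{v'}$. So all these children are mapped into $T_{v'}$. Comparing them and merging with (2) proves the claim.

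With (3) we get $a{\restriction}m'<b{\restriction}m'$, hence $a<b$. This proves (1).

Finally, comparing the children of $\rho$ gives $s\le t$. ∎

## 4. The graphs

Let $T$ be an $r$-tree. Put $W=r+1+\sum_{u\neq\rho}w(u)$ and $n=4W$. The graph $\Gamma(T)$ has three sorts of vertices.

**Bodies.** Each node $t$ has its own subgraph $I_t$, its *body*. The body of the root is $K_6$, and the body of a cap is $K_5$. The body of a main node is the Cartesian product of an $n$-cycle and an $n$-vertex path. We draw it as $n$ concentric *rings* crossed by $n$ *spokes*.

**Links.** For each $u\ne\rho$ take an ordered set $J_u$ of $\max(1,w(u)-r)$ new vertices, called *links*. Join each of them to both $I_u$ and $I_{u^-}$, as follows.

- At a complete body, join it to two vertices.
- For main $p$, the single link in $J_{p^*}$ is called $x_p$. Join it to the whole innermost ring of $I_p$.
- In all other cases, join it to two consecutive vertices of the outermost ring. Different links use disjoint pairs. The pairs used by $J_u$ form an interval of the ring, in clockwise order at $u^-$ and in anticlockwise order at $u$.

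Let $B_t$ consist of the vertices of $I_t$ and the links of all tree edges at $t$.

**Apices.** Each node $t$ has a set $A_t=\{a_t^1,\dots,a_t^r\}$ of *apices*, joined to each other and to all of $B_t$. Identify $a_u^i$ with $a_{u^-}^i$ whenever $i<w(u)$, and discard parallel edges.

The sets $V_t=A_t\cup B_t$ form a tree-decomposition of $\Gamma(T)$ along $T$. The separator $Z_u=V_u\cap V_{u^-}$ consists of $J_u$ and $\min(r,w(u)-1)$ apices. Thus
$$|Z_u|=w(u).$$

Call $e_u$ *thin* if $w(u)\le r+1$, and *thick* otherwise. A thin edge has one link, and its separator is a clique. A thick edge joins main nodes and has at least two links.

The components of $T$ minus its thin edges are its *pieces*. The root and each cap form singleton pieces. All other pieces consist of main nodes and are called *main*. If $t$ is the root or a cap, its *core* $C_t$ is the clique $I_t\cup A_t$, of size $r+6$ or $r+5$ respectively.

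All nodes of a piece $P$ have the same apex set $A_P$. Let $H_P$ be the graph induced on $\bigcup_{t\in P}B_t$, and let $\Gamma_P$ be the graph induced on $V_P=\bigcup_{t\in P}V_t$. Then $\Gamma_P$ is the complete join of $H_P$ with the clique $A_P$. For main $P$, let $y_P$ be the link of the thin edge leading from $P$ towards the root.

**Lemma 4.1.**

(a) Each $\Gamma_P$ is $(r+2)$-connected.

(b) If $P$ is main, one can add to $H_P$ a vertex $z$, adjacent to $y_P$ and to a vertex of each body in $P$, so that the resulting graph $H_P^+$ is planar.

(c) $\Gamma(T)-Z_u$ has exactly two components. One contains the bodies of the nodes of $T_u$, and the other contains all other bodies.

(d) $\Gamma(T)$ has no $K_{r+7}$ minor.

*Proof.* (a) Each $B_t$ induces a 2-connected graph, and neighbouring nodes of $P$ share at least two links. So $H_P$ is 2-connected.

(b) Draw each body $I_p$ in a disc bounded by its outermost ring, with $x_p$ at the centre. Join the discs by a band for each edge of $P$, and draw the links of that edge side by side in the band. Draw each remaining link in a small bump on its disc. Since $P$ is a tree, the union is a closed disc. Its boundary can be taken to pass through $y_P$. It also passes through a vertex of each body, because each outermost ring has a vertex not used by links. Put $z$ outside.

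(c) The set $Z_u$ separates the two families of bodies and meets no body. Each vertex of $V_t$ has a neighbour in the connected graph $I_t$. For $v\ne u$, the links in $J_v$ avoid $Z_u$ and join $I_v$ to $I_{v^-}$.

(d) The graph $\Gamma(T)$ is obtained by gluing the $\Gamma_P$ along cliques, so any complete minor of it is a minor of some $\Gamma_P$. For main $P$, the graph $\Gamma_P$ is planar after deleting $r$ vertices, so it has no $K_{r+5}$ minor. Every other $\Gamma_P$ is glued along cliques from cliques of size at most $r+6$. ∎

### Bulks

Let $X$ be a set of vertices of $\Gamma(T)$. We define the *bulk* $\beta_X(t)$, a component of $\Gamma(T)-X$, in two cases.

- If $|X|\le r+1$ and $t$ lies in the piece $P$, it is the component containing $\Gamma_P-X$.
- If $|X|\le W$ and $t$ is main, it is the component containing all rings and spokes of $I_t$ that avoid $X$. There are at least three of each, and their union is connected.

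The two definitions agree when both apply.

**Lemma 4.2.** If $|X|\le w(u)$ and $\beta_X(u)\ne\beta_X(u^-)$, then $X=Z_u$.

*Proof.* If $e_u$ is thin, a vertex of $Z_u\setminus X$ would lie in both bulks. So $Z_u\subseteq X$, and equality follows by counting.

Let $e_u$ be thick. All $r$ apices in $Z_u$ lie in $X$, since they are adjacent to both bulks. For $j\in J_u$, let $F_j$ consist of $j$ and the four spokes ending at its neighbours in the two bodies. These $w(u)-r$ sets are disjoint. If $j\notin X$ and $|X\cap F_j|\le1$, then $j$ joins two spokes that avoid $X$, one in each body, and the bulks coincide. So for each $j$, either $j\in X$ or $|X\cap F_j|\ge2$. As $|X|\le w(u)$, we get $X=Z_u$. ∎

We shall use the following configuration twice. Let $u$ be main and $|X|\le W$. Choose two rings and three spokes of $I_u$ that avoid $X$. Let $M_4$ be the outer of the two rings. Partition the inner one into three arcs, each meeting one chosen spoke. For $i=1,2,3$, let $M_i$ be the $i$-th arc together with the part of its spoke strictly inside $M_4$.

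The sets $M_1,\dots,M_4$ are disjoint, connected, pairwise adjacent and contained in $\beta_X(u)$. The first three are adjacent to $x_u$. We call the four sets a **frame** for $(u,X)$.

## 5. From minors to tight maps

**Proposition 5.1.** Let $S$ and $T$ be $r$-trees. If $\Gamma(S)$ is a minor of $\Gamma(T)$, then there is a tight map $S\to T$.

*Proof.* Fix a minor model $\mu$. It assigns disjoint nonempty connected *branch sets* $\mu(x)$ in $\Gamma(T)$ to the vertices $x$ of $\Gamma(S)$, with adjacent vertices receiving adjacent sets. Write $\mu(M)=\bigcup_{x\in M}\mu(x)$. Below, $W$ and $n$ are the parameters of $S$.

For a non-root node $v\in T$, put
$$X_v=\{x:\mu(x)\cap Z_v\ne\emptyset\},\qquad\text{so that}\quad|X_v|\le w(v).$$
The two components of $\Gamma(T)-Z_v$ are the *sides* of $e_v$. The *side of* a node $t\in T$ is the one containing $I_t$; it contains $V_t\setminus Z_v$. We use two observations.

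**(O1)** Each component of $\Gamma(S)-X_v$ is mapped into one side of $e_v$. If it contains a vertex whose branch set meets $V_t$, this is the side of $t$.

**(O2)** Let $Q$ be a piece of $T$. If a connected set meets $V_Q$, then its *trace*, meaning its intersection with $V_Q$, is connected. Indeed, any excursion of a path outside $V_Q$ starts and ends in the separator of one thin edge, and that separator is a clique. Applying this to a union shows that two disjoint adjacent connected sets that both meet $V_Q$ have adjacent traces.

**Step 1. For each piece $P$ of $S$ there is a piece $\hat P$ of $T$ such that $\mu(x)$ meets $V_{\hat P}$ for all $x\in V_P$.**

For a thin edge $e_v$ of $T$, the graph $\Gamma_P-X_v$ is nonempty and connected by Lemma 4.1(a). Orient $e_v$ towards the side into which this graph is mapped. Let $\hat P$ be a sink in the resulting orientation of the tree of pieces.

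If $x\in V_P$ and $\mu(x)$ missed $V_{\hat P}$, then $\mu(x)$ would lie in the far side of a thin edge at $\hat P$. This contradicts the orientation.

By (O2), the traces form a minor model of $\Gamma_P$ in $\Gamma_{\hat P}$.

**Step 2. If $P$ is main, then so is $\hat P$, and the vertices whose branch sets meet $A_{\hat P}$ are exactly those of $A_P$.**

The graph $\Gamma_P$ has $n>r+6$ disjoint edges, and hence so does $\Gamma_{\hat P}$. In the graph of a non-main piece, the core meets every edge. So $\hat P$ is main.

Let $X$ be the set of vertices whose branch sets meet $A_{\hat P}$. Then $|X|\le r$, and $\Gamma_P-X$ is a minor of the planar graph $H_{\hat P}$. Take any $u\in P$. A vertex of $A_P\setminus X$, together with a frame for $(u,X)$, would give a $K_5$ minor of $\Gamma_P-X$. Hence $X=A_P$.

**Step 3. Definition of $f$.**

Let $t\in S$ be the root or a cap. Its core contains $K_{r+5}$, which is not a minor of the graph of a main piece. So Step 1 assigns to $\{t\}$ a singleton piece $\{f(t)\}$, where $f(t)$ is the root or a cap.

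For $x\in C_t$, the trace of $\mu(x)$ meets $C_{f(t)}$. Otherwise it would be a single link, since links are pairwise nonadjacent. A link has only $r+2$ neighbours in $\Gamma_{\{f(t)\}}$, while $x$ has at least $r+4$ neighbours in $C_t$.

Counting now gives $f(\rho)=\rho$. Two different cores have at least $r+10$ vertices in their union, so $f$ is injective on the root and caps. In particular it maps caps to caps. Extend $f$ to main nodes by the equation $f(u)^*=f(u^*)$. Then $f$ is injective and preserves the kinds of nodes. It remains to prove $(*)$.

**Step 4. If $u$ lies in the main piece $P$, then $f(u)\in\hat P$ and $x_{f(u)}\in\mu(x_u)$.**

The $r+1$ vertices of $Z_{u^*}=\{x_u\}\cup A_P$ belong to both $V_P$ and $V_{u^*}$. So their branch sets meet both $V_{\hat P}$ and $V_{f(u)^*}$. They therefore meet the separator of every edge on the path from $f(u)^*$ to $\hat P$, and all these edges have weight at least $r+1$.

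Children of caps have weight at most $r$. So the path first goes to $f(u)$, and it passes through no other cap. Any further edges on it would be thick. Hence $f(u)\in\hat P$.

Finally, $\mu(x_u)$ meets $Z_{f(u)^*}=\{x_{f(u)}\}\cup A_{\hat P}$, and it avoids $A_{\hat P}$ by Step 2.

**Step 5. Let $u\in S$, and let $e_v$ be an edge of $T$ for which $\beta_{X_v}(u)$ is defined. Then this bulk is mapped into the side of $f(u)$.**

Let $P$ be the piece of $u$. By Steps 3 and 4 we have $f(u)\in\hat P$. If $e_v$ is not an edge inside $\hat P$, then all nodes of $\hat P$ have the same side, and the claim follows from Step 1 and (O1).

So let $e_v$ be an edge inside $\hat P$. Then $P$ is main. Suppose the claim fails, and choose a frame $M_1,\dots,M_4$ for $(u,X_v)$.

Let $Y$ be the union of the sets $B_t$ over the nodes $t\in\hat P$ that have the same side as $f(u)$. It is connected in $H_{\hat P}$, and it contains $I_{f(u)}$ and $x_{f(u)}$. It is contained in the union of $Z_v$ and the side of $f(u)$. By our supposition, it is therefore disjoint from every $\mu(M_i)$.

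Choose a path $N$ in $\Gamma(S)$, using no apices, as follows. Start in $I_\rho$ and follow the tree path to $u$ through bodies and links. Then run inwards from the outermost ring of $I_u$ along a spoke, stopping just before the first vertex of $M_4$. The path $N$ contains $y_P$, is disjoint from the frame, and is adjacent to $M_4$.

The connected set $\mu(N)$ meets the root bag of $T$ and also $V_{\hat P}$. So it meets the separator of the edge leading from $\hat P$ towards the root. It avoids $A_{\hat P}$ by Step 2. Hence $y_{\hat P}\in\mu(N)$.

Take the traces on $V_{\hat P}$ of $\mu(M_1),\dots,\mu(M_4)$, $\mu(N)$ and $\mu(x_u)$. By Step 2 they lie in $H_{\hat P}$. By (O2), the first four are disjoint, connected and pairwise adjacent. In $H_{\hat P}^+$, form a fifth set
$$Y\cup\{z\}\cup\bigl((\mu(N)\cup\mu(x_u))\cap V_{\hat P}\bigr).$$

This set is disjoint from the first four. It is connected, because $z$ is adjacent to $y_{\hat P}$ and to $I_{f(u)}$, and because $x_{f(u)}\in Y\cap\mu(x_u)$. It is adjacent to the first three sets through the trace of $\mu(x_u)$, and to the fourth through the trace of $\mu(N)$.

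We have found a $K_5$ minor in the planar graph $H_{\hat P}^+$, a contradiction.

**Step 6. The map $f$ satisfies $(*)$.**

Let $e_v$ lie on the path between $f(u^-)$ and $f(u)$, and suppose $w(v)\le w(u)$. Then $|X_v|\le w(u)$, so both $\beta_{X_v}(u)$ and $\beta_{X_v}(u^-)$ are defined. By Step 5 they are mapped into different sides, so they are distinct. Lemma 4.2 gives $X_v=Z_u$. In particular, $w(v)=w(u)$.

By Lemma 4.1(c), these two bulks are the only components of $\Gamma(S)-X_v$. Every body $I_t$ of $\Gamma(S)$ avoids $X_v$ and is mapped into the side of $f(t)$. For main $t$ this follows from Step 5, and for other $t$ from Step 3 and (O1).

Since $f(\rho)=\rho$, the component containing the root body is mapped into the side of the root. The other component is mapped into the other side. Thus $f(t)\in T_v$ if and only if $t\in S_u$, and so $u\trianglelefteq v$. ∎

## 6. Proofs of the main theorems

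*Proof of Theorem A.* Take $r=k+1$ and put $\Gamma_k(t)=\Gamma(T(t))$, making the choices in the construction in a fixed order. By Lemma 4.1(d), this graph has no $K_{k+8}$ minor. Propositions 5.1 and 3.1 give the implication. ∎

*Proof of Theorem B.* (1) The proof of Theorem A concerns only finite objects and uses induction only for primitive recursive predicates. Its one topological fact, that planar graphs have no $K_5$ minor, can be handled with rotation systems and Euler's formula. So the proof can be carried out in $\mathsf{RCA}_0$, uniformly in $k$.

Suppose that $\theta>t_0>t_1>\cdots$. By Lemma 2.1(a), $t_0<\theta_k$ for some $k$. The sequence $(\Gamma_k(t_i))_i$ exists in $\mathsf{RCA}_0$. By Theorem A, no member of it is a minor of a later one, contrary to GMT.

(2) An order-reflecting map from an ordinal $\alpha$ into a well-quasi-order shows that its maximal order type [5] is at least $\alpha$. Apply this to each $\theta_k$, and use $\sup_k\theta_k=\theta$.

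(3) We use the classical ordinal analysis of $\Pi^1_1\text{-}\mathsf{CA}$ (see [3] and [8, §§3–4]). This theory proves $\mathrm{WO}(a)$ for each notation $a<\psi_0(\Omega_\omega\cdot\varepsilon_0)$, but it does not prove $\mathrm{WO}(\psi_0(\Omega_\omega\cdot\varepsilon_0))$.

The notation for this ordinal is $D_0D_\omega D_0D_10$, which is below $\theta_1$. By the argument for (1) with $k=1$, GMT for $K_9$-minor-free graphs implies $\mathrm{WO}(\theta_1)$. It is therefore unprovable in $\Pi^1_1\text{-}\mathsf{CA}$. That theory does prove $\mathrm{WO}(\psi_0(\Omega_\omega))$, and hence all four statements listed in the introduction. ∎

## 7. The labelled immersion theorem

When labels are available, the iteration of [4] can be applied directly. An *immersion* of one finite loopless multigraph in another is an injection on vertices, together with pairwise edge-disjoint paths representing the edges. For vertex-labelled graphs we also require that each vertex is mapped to one with at least as large a label.

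The labelled immersion theorem (LIT) says that graphs labelled from any well-quasi-order are well-quasi-ordered by immersion [11]. Krombholz and Rathjen [8, §4] proposed it as a candidate for a better lower bound.

**Theorem C.** $\mathsf{ACA}_0+\mathrm{LIT}$ proves $\mathrm{WO}(a)$ for each $a<\psi_0(\Omega_\omega\cdot\Omega_1)$. In particular, $\Pi^1_1\text{-}\mathsf{CA}$ does not prove LIT.

*Proof.* We first derive the principle
$$\mathrm{WO}(c)\to\mathrm{WO}(D_0D_\omega c)\qquad\text{for }c<D_10\text{ with }D_0D_\omega c\in OT.\tag{4}$$
Assume $\mathrm{WO}(c)$. The weakly decreasing sums of terms $D_\omega d$ with $d<c$ are ordered like $\omega^c$, so $\mathsf{ACA}_0$ proves them well-ordered. Let $Q$ be this order together with one new incomparable element.

For $t<D_0D_\omega c$, take $T(t)$ with $k=1$ and delete all caps and their descendants. Replace each remaining edge $e_u$ by $w(u)$ parallel edges. Give the root the new label, and give a node $u$ with $[u]=D_ma$ the label $a{\restriction}\omega$. By Lemma 2.1(b), these labels lie in $Q$.

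Consider a labelled immersion $f$ of the graph for $s$ in the graph for $t$. It maps root to root. If $e_v$ lies between $f(u^-)$ and $f(u)$, edge-disjointness gives $w(u)\le w(v)$. If equality holds, the images of the ends of no other tree edge are separated by $e_v$, and hence $u\trianglelefteq v$. Thus $(*)$ holds for the pruned trees.

The proof of Proposition 3.1 now applies, with inequality (2) supplied by the labels, and yields $s\le t$. So LIT implies (4).

Put $c_0=0$ and $c_{i+1}=D_0D_\omega c_i$. These terms increase and belong to $OT$, and (4) proves each $\mathrm{WO}(c_i)$ in turn.

They are cofinal in $\theta_1$, by induction on the length of $t<\theta_1$. Indeed, either $t<c_1$, or the first summand of $t$ is $D_0(D_\omega d+\cdots)$. In the second case $d<\theta_1$ by Lemma 2.1(b) and (NF). So $d<c_i$ for some $i$, and $t<c_{i+1}$. ∎

## 8. What remains open

We have not determined the exact strength of GMT. Theorem B and the upper bound of [8] place it between $\psi_0(\Omega_\omega^2)$ and $\psi_0(\Omega_\omega^{\omega^\omega})$. It is natural to ask whether GMT is equivalent to $\mathrm{WO}(\psi_0(\Omega_\omega^2))$ over $\mathsf{ACA}_0$.
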